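\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\ic}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\bn}{{\boldsymbol{\nu}}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{result}[theorem]{Meta-theorem}

\begin{document}

\title[Almost global existence for Euler--Maxwell]{Almost global existence for the two-fluid Euler--Maxwell system on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

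\begin{abstract}
We prove that the constant equilibria of the two-fluid Euler--Maxwell system on the three dimensional torus are almost globally stable under irrotational perturbations. Assume that the two sound speeds and the speed of light are distinct. Then, for every period outside a set of Hausdorff dimension zero, every $r$ and every large enough $s$, a perturbation of size $\varepsilon\ll1$ in $H^s$ generates a solution which stays of size $\varepsilon$ in $H^s$ for $|t|\leq\varepsilon^{-r}$. No damping and no symmetry are assumed. The result follows from an abstract theorem on quasilinear Hamiltonian hyperbolic systems on $\mathbb T^d$. This theorem also covers plasmas with more species, and the Euler--Poisson systems in every dimension.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study the lifespan of small periodic motions of a collisionless fluid plasma. For irrotational flows, the Euler--Maxwell and Euler--Poisson systems belong to the class of quasilinear Hamiltonian systems
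\begin{equation}\label{eq:pde}
\partial_tU=X(U):=-\ic\,\Omega(D)\nabla h(U),\qquad t\in\mathbb R,\quad x\in\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d .
\end{equation}
Here $U(t,x)\in\mathbb R^n$, $\Omega(D)$ is a self-adjoint Fourier multiplier of order one, and the energy density $h(u)=\frac12|u|^2+O(|u|^3)$ is smooth near $0\in\mathbb R^n$. For data of size $\varepsilon$ in $H^s$, the theory of symmetric hyperbolic systems provides a solution for times of order $\varepsilon^{-1}$. For a neutral gas one cannot do better, because plane waves form shocks on this time scale.

\medskip

In a plasma, the electromagnetic field makes the waves dispersive. On $\mathbb R^3$, where small perturbations of a neutral gas may still blow up \cite{Sid85}, dispersion is strong enough to yield global irrotational solutions. This was proved for the electrons by Guo \cite{Guo98} and Germain--Masmoudi \cite{GM14}, and for the full two-fluid Euler--Maxwell system by Guo--Ionescu--Pausader \cite{GIP16}. These proofs rest on the decay of linear waves, which fails on a torus. In the periodic case, Zheng \cite{Zhe19} reached the time $\varepsilon^{-2}$ for the electron Euler--Poisson system in dimension two, with an explicit dependence on the period. For the undamped periodic two-fluid system, we know of no result going beyond the local theory for general small irrotational data.

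\medskip

In the absence of decay, the natural tool is the Birkhoff normal form. It requires lower bounds on the nontrivial combinations $\omega_1\pm\cdots\pm\omega_q$ of the linear frequencies $\omega_1\geq\cdots\geq\omega_q$. When the bound is a negative power of $\omega_3$, one expects stability for times $\varepsilon^{-r}$ with $r$ arbitrary. Such \emph{almost global} results go back to \cite{Bam03,BG06} for semilinear equations. For quasilinear ones, they were obtained by Delort on the circle and on spheres \cite{Del12,Del15}; see also \cite{BD18,BMM24} for water waves with a one dimensional interface.

\medskip

On tori of dimension $d\geq2$, one can usually bound the small divisors only by a negative power of the largest frequency $\omega_1$. Bernier--Faou--Gr\'ebert \cite{BFG20} and Bambusi--Bernier--Gr\'ebert--Imekraz \cite{BBGI25} showed that this is enough for the almost global existence of solutions to \emph{semilinear} equations, with a control in a weaker norm than that of the data. For quasilinear equations on these tori, the results we found in the literature reach a fixed power of $\varepsilon$. We refer to \cite{DS04,FGI23} for Klein--Gordon and Schr\"odinger equations, and to \cite{IP19,FMM26} for gravity-capillary waves, for which the time $\varepsilon^{-2}$ was obtained recently. We prove a statement of the following type.

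\begin{result}
Assume that the characteristic speeds of \eqref{eq:pde} are isotropic at $U=0$ and have constant multiplicity, and that the linear frequencies satisfy a weak non resonance condition. Then, for all $r\geq1$ and $s$ large enough, irrotational solutions of initial size $\varepsilon\ll1$ in $H^s$ stay of size $\varepsilon$ in $H^s$ for $|t|\leq\varepsilon^{-r}$.
\end{result}

The rigorous version is Theorem \ref{thm:main}. Its main application is Theorem \ref{thm:EM}, on the Euler--Maxwell system. Theorem \ref{thm:EP} deals with the Euler--Poisson systems. In both cases the physical constants are fixed and the period is the only parameter.

\subsection*{Basic notations}
We write $a\lesssim b$ if $a\leq Cb$, and indicate by subscripts the relevant parameters on which $C$ depends. We set $\langle k\rangle=(1+|k|^2)^{1/2}$. The torus carries its normalized measure, $\langle\cdot,\cdot\rangle$ is the Hermitian product of $L^2(\mathbb T^d;\mathbb C^n)$, linear in the first variable, and $\|\cdot\|_s$ is the $H^s$ norm. The projections on the Fourier modes $|k|\leq\lambda$ and $|k|>\lambda$ are $\one_{\leq\lambda}$ and $\one_{>\lambda}$, and we set $U_{\leq\lambda}=\one_{\leq\lambda}U$, $U_{>\lambda}=\one_{>\lambda}U$. We fix a smooth function $\chi:\mathbb R\to[0,1]$ equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

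\section{Abstract theorem}

Let $\Omega(k)$, $k\in\mathbb Z^d$, be Hermitian $n\times n$ matrices with $\Omega(-k)=-\overline{\Omega(k)}$, so that $-\ic\Omega(D)$ is real and skew-adjoint. The phase space is
$$
\mathcal H^s:=\big\{U\in H^s(\mathbb T^d;\mathbb R^n)\ \big|\ \widehat U(k)\in\Ran\Omega(k)\ \text{for all }k\neq0\big\}.
$$
It is preserved by \eqref{eq:pde}. In the applications, it encodes Gauss's law and the irrotationality. We denote by $\mathfrak F$ the set of all positive eigenvalues of the matrices $\Omega(k)$, $k\in\mathbb Z^d$, and we make three assumptions.

\begin{itemize}
\item[(H1)] \emph{Isotropic speeds.} There are a real symmetric matrix $A(\xi)$, linear in $\xi$, and distinct nonzero real numbers $c_\alpha$, such that for large $|\xi|$ the matrix $\Omega$ extends smoothly to $\xi\in\mathbb R^d$ and
$$
A(\xi)=\sum_\alpha c_\alpha|\xi|\,\Pi^0_\alpha(\xi),\qquad \Omega(\xi)=\sum_\alpha\Lambda_\alpha(\xi)\,\Pi_\alpha(\xi).
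$$
These are spectral decompositions, with the kernels omitted. The functions $\Lambda_\alpha-c_\alpha|\xi|$ and $\Pi_\alpha-\Pi_\alpha^0$ are symbols of order $0$ and $-1$ respectively.

\item[(H2)] \emph{Constant multiplicity.} For small $u\in\mathbb R^n$ and $|\xi|=1$, the matrix $A(\xi)h''(u)$ has a single, possibly multiple, eigenvalue close to each $c_\alpha$.

\item[(H3)] \emph{Non resonance.} For each $q\geq1$ there is $\tau_q>0$ with the following property. Let $N\geq2$ and let $\omega_1,\dots,\omega_q\in\mathfrak F\cap(0,N]$ be distinct. Let $a_1,\dots,a_q\in\mathbb Q^d$ be not all zero, with entries whose numerators and denominators are bounded by $N$. Then
\begin{equation}\label{eq:NR}
\big|\,|\omega_1a_1+\cdots+\omega_qa_q|-c\,\big|\geq N^{-\tau_q}\qquad\text{for }c=0\text{ and for }c=|c_\alpha|,\text{ all }\alpha .
\end{equation}
\end{itemize}

\begin{theorem}\label{thm:main}
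Assume {\rm (H1), (H2), (H3)}. For every $r\geq1$ there is $s_r$, and for every $s\geq s_r$ there is $\varepsilon_0>0$, such that the following holds. If $U^{(0)}\in\mathcal H^s$ and $\varepsilon:=\|U^{(0)}\|_s\leq\varepsilon_0$, then \eqref{eq:pde} has a unique solution
$$
U\in C^0([-\varepsilon^{-r},\varepsilon^{-r}];\mathcal H^s)\cap C^1([-\varepsilon^{-r},\varepsilon^{-r}];\mathcal H^{s-1})
$$
with $U(0)=U^{(0)}$, and $\|U(t)\|_s\lesssim_s\varepsilon$ on this interval.
\end{theorem}

Some comments on the statement are in order.
\begin{itemize}
\item No derivative is lost: the solution is controlled in the norm in which the datum is small.
\item For $c=0$, \eqref{eq:NR} is the weak non resonance condition of the introduction. The frequencies may have unbounded multiplicity, and the normal form need not be integrable.
\item The case $c=|c_\alpha|$ is specific to quasilinear problems. A wave packet with a large wave vector $\xi$ moves with velocity $c_\alpha\xi/|\xi|$. It resonates with a harmonic $e^{\ic(k\cdot x-\omega t)}$ of the background when $c_\alpha k\cdot\xi/|\xi|=\omega$. The vector $\xi$ is then pushed along $k$, at a rate proportional to $|\xi|$. If the resonant vectors $k$ spanned a space containing $\xi$, exponential growth would be possible. Condition \eqref{eq:NR} excludes this.
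\end{itemize}

We now describe the proof and its relation to earlier work.
\begin{itemize}
\item We use two techniques from \cite{BFG20,BBGI25}. The frequencies are cut at a small power of $\varepsilon^{-1}$, which makes the small divisors harmless, and the high modes are controlled through their total action. In those papers, Sobolev norms are then estimated thanks to a commutator which gains a derivative. For \eqref{eq:pde} this commutator is as large as the norm itself.
\item We prove instead that the action located above \emph{each} large threshold $\lambda$ is almost conserved. For this, ``above $\lambda$'' has to be measured by a function $p_\alpha(\xi)\sim|\xi|$ which all the resonances leave invariant (Lemma \ref{lem:weight}). The use of resonant zones and of directions of fast drift is due to Nekhoroshev \cite{Nek77}; see \cite{BLM22} for its pseudodifferential version, for lower order perturbations of the Laplacian.
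\item We never change variables in the PDE. The normal form is purely formal, and only serves to produce an operator which almost commutes with the linearized equation. Truncating a formal series would leave a small but unbounded error. We remove it by using the exact characteristic projectors in the principal symbol (Proposition \ref{prop:high}).
\end{itemize}

\section{Applications}

We consider $m$ species of charged fluids on $\mathbb T^d_R=(\mathbb R/2\pi R\mathbb Z)^d$. The species $j$ has density $\rho_j$, velocity $v_j$, charge to mass ratio $e_j\neq0$ and a smooth pressure law $\mathsf p_j$. We fix densities at rest $\bar\rho_j>0$ with $\mathsf p_j'(\bar\rho_j)>0$. The sound speeds are $c_j=\mathsf p_j'(\bar\rho_j)^{1/2}$.

\subsection{The Euler--Maxwell system}
Let $d=3$, $m\geq2$ and $\sum_je_j\bar\rho_j=0$. The two-fluid model of \cite{GIP16} corresponds to $m=2$. With the speed of light equal to $1$, the system reads
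\begin{equation}\label{eq:EM}\tag{EM}
\left\{\begin{aligned}
&\partial_t\rho_j+\dive(\rho_jv_j)=0,\\
&\partial_tv_j+v_j\cdot\nabla v_j+\rho_j^{-1}\nabla\mathsf p_j(\rho_j)=e_j(E+v_j\times B),\\
&\partial_tB+\curl E=0,\qquad\partial_tE-\curl B=-\textstyle\sum_je_j\rho_jv_j .
\end{aligned}\right.
\end{equation}
As in \cite{GIP16}, we impose Gauss's laws and the vanishing of the generalized vorticities. These conditions are propagated by the flow:
\begin{equation}\label{eq:constraints}
\dive E=\sum_je_j\rho_j,\qquad\dive B=0,\qquad\curl v_j+e_jB=0\quad(1\leq j\leq m).
\end{equation}

\begin{theorem}\label{thm:EM}
Assume that $1,c_1,\dots,c_m$ are pairwise distinct. There is a set $\mathcal N\subset(0,\infty)$ of Hausdorff dimension zero such that the following holds for all $R\notin\mathcal N$, all $r\geq1$ and all $s$ large enough. If the initial datum satisfies \eqref{eq:constraints} and
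$$
\varepsilon:=\|(\rho-\bar\rho,v,E,B)(0)\|_{H^s(\mathbb T^3_R)}
$$
is small enough, then \eqref{eq:EM} has a unique solution in $C^0([-\varepsilon^{-r},\varepsilon^{-r}];H^s(\mathbb T_R^3))$, and
$$
\|(\rho-\bar\rho,v,E,B)(t)\|_{H^s(\mathbb T^3_R)}\lesssim_{s,R}\varepsilon\qquad\text{for }|t|\leq\varepsilon^{-r}.
$$
\end{theorem}

\begin{remark}
Some assumption on the speeds is necessary. Take two identical species with opposite charges. The solutions with $\rho_1=\rho_2$, $v_1=v_2$ and $E=B=0$ are those of the compressible Euler equations, and they may form shocks in time $O(\varepsilon^{-1})$.
\end{remark}

\subsection{The Euler--Poisson systems}
Let now $d\geq1$ and $m\geq1$ be arbitrary. The electrostatic model is
\begin{equation}\label{eq:EP}\tag{EP}
\left\{\begin{aligned}
&\partial_t\rho_j+\dive(\rho_jv_j)=0,\\
&\partial_tv_j+v_j\cdot\nabla v_j+\rho_j^{-1}\nabla\mathsf p_j(\rho_j)=e_j\nabla\phi,\qquad
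\Delta\phi=\textstyle\sum_je_j(\rho_j-\bar\rho_j).
\end{aligned}\right.
\end{equation}
For $m=1$ and $d=2$, it is the system studied in \cite{Zhe19}.

\begin{theorem}\label{thm:EP}
Assume that $c_1,\dots,c_m$ are pairwise distinct. For all $R$ outside a set of Hausdorff dimension zero, all $r\geq1$ and all $s$ large enough, the following holds. Assume that, at $t=0$, the $v_j$ are curl free, $\sum_je_j(\rho_j-\bar\rho_j)$ has zero mean, and $\varepsilon:=\|(\rho-\bar\rho,v)\|_{H^s(\mathbb T_R^d)}$ is small enough. Then \eqref{eq:EP} has a unique solution in $C^0([-\varepsilon^{-r},\varepsilon^{-r}];H^s(\mathbb T^d_R))$, and $\|(\rho-\bar\rho,v)(t)\|_{H^s(\mathbb T^d_R)}\lesssim_{s,R}\varepsilon$ on this interval.
\end{theorem}

\section{Proofs of the applications}

\subsection{Euler--Maxwell}\label{sub:EM}\

\noindent\underline{\emph{Step 1: Formalism.}} Dilating $t$ and $x$ by $R$ brings us to $\mathbb T^3$ and replaces $e_j$ by $Re_j$. Norms and times change by constant factors, which we absorb by applying Theorem \ref{thm:main} with $r+1$. Define $\varphi_j$ by $\varphi_j''(\rho)=\mathsf p_j'(\rho)/\rho$ and $\varphi_j(\bar\rho_j)=\varphi_j'(\bar\rho_j)=0$. Since $v\cdot\nabla v=\frac12\nabla|v|^2-v\times\curl v$, under the constraints the momentum equation is equivalent to
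$$
\partial_tv_j+\nabla\big(\tfrac12|v_j|^2+\varphi_j'(\rho_j)\big)=Re_jE .
$$
We set
$$
\eta_j=c_j\bar\rho_j^{-1/2}(\rho_j-\bar\rho_j),\qquad u_j=\bar\rho_j^{1/2}v_j,\qquad w_j=e_j\bar\rho_j^{1/2},\qquad U=(\eta,u,E,B),
$$
$$
h(U)=\sum_j\big(\tfrac12\rho_j|v_j|^2+\varphi_j(\rho_j)\big)+\tfrac12|E|^2+\tfrac12|B|^2=\tfrac12|U|^2+O(|U|^3).
$$
The system then takes the form \eqref{eq:pde}, with
\begin{equation}\label{eq:J}
-\ic\Omega(D)\begin{pmatrix}\eta_j\\u_j\\E\\B\end{pmatrix}=
\begin{pmatrix}-c_j\dive u_j\\-c_j\nabla\eta_j+Rw_jE\\ \curl B-R\sum_jw_ju_j\\-\curl E\end{pmatrix}.
\end{equation}
The constraints become
\begin{equation}\label{eq:constraints2}
\dive E=R\sum_j\frac{w_j}{c_j}\eta_j,\qquad\dive B=0,\qquad\curl u_j+Rw_jB=0 .
\end{equation}
The right hand side of \eqref{eq:J} always satisfies them, so they are propagated by \eqref{eq:pde}.

\medskip

\noindent\underline{\emph{Step 2: Validity of the assumptions.}} Let $\xi\neq0$, and split the vector fields into components parallel and orthogonal to $\xi$. The matrix $\Omega(\xi)$ vanishes on $B^\parallel$. It exchanges the component $u^\parallel$ with $(\eta,E^\parallel)$, and the component $E^\perp$ with $(u^\perp,B^\perp)$. Its square acts on $u^\parallel\in\mathbb C^m$ and on $E^\perp$ respectively as
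\begin{equation}\label{eq:squares}
|\xi|^2\operatorname{diag}(c_j^2)+R^2ww^{\mathsf T}\qquad\text{and}\qquad|\xi|^2+R^2|w|^2 .
\end{equation}
Hence the nonzero eigenvalues of $\Omega(\xi)$ are the $2m$ square roots of the eigenvalues of the first matrix, and the double eigenvalues $\pm(|\xi|^2+R^2|w|^2)^{1/2}$. Those of $\Omega(0)$ are $\pm R|w|$.

In particular $\Omega(\xi)$ has rank $2m+4$. This is also the dimension of the space defined by \eqref{eq:constraints2} at frequency $\xi$, so this space is $\Ran\Omega(\xi)$. Thus the data of Theorem \ref{thm:EM} belong to $\mathcal H^s$.

Let $A$ be obtained by setting $R=0$ in \eqref{eq:J}. Its nonzero eigenvalues are $\pm c_j|\xi|$, which are simple, and $\pm|\xi|$, which are double. The matrix $\Omega(\xi)/|\xi|$ is a smooth function of $(\xi/|\xi|,1/|\xi|)$, equal to $A(\xi/|\xi|)$ when $1/|\xi|=0$, and the multiplicities agree. So (H1) follows from the Riesz formula for the spectral projectors.

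The matrix $A(\xi)h''$ does not couple the fluids with $(E,B)$, and its $(E,B)$ block does not depend on $U$. Since the acoustic eigenvalues are simple, (H2) holds. Finally, (H3) is Proposition \ref{prop:NR} in the appendix. This proves Theorem \ref{thm:EM}.

\subsection{Euler--Poisson}
We rescale as above and take $U=(\eta,u,E)$, where $E$ is the electric field. Let $\mathbb G=\nabla\Delta^{-1}\dive$ be the projection on gradients. We get \eqref{eq:pde} with the same $h$, without $B$, and with
$$
-\ic\Omega(D)(\eta,u,E)=\Big(-c_j\dive u_j,\ -c_j\nabla\eta_j+Rw_j\mathbb GE,\ -R\sum_jw_j\mathbb Gu_j\Big).
$$
Now $\Omega(0)=0$, and for $\xi\neq0$ only the parallel part of Subsection \ref{sub:EM} remains. The range of $\Omega(\xi)$ has dimension $2m$. It consists of the vectors which satisfy Gauss's law and for which $u_j$ and $E$ are parallel to $\xi$. The nonzero eigenvalues of $A$ are simple, so (H1) and (H2) follow as before. Proposition \ref{prop:NR} gives (H3), and Theorem \ref{thm:EP} follows.

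\section{Functional setting}

In Sections 5 to 7 we assume (H1), (H2) and (H3). We fix an integer $K\geq3$, on which all constants may depend. We write $\Omega$ for $\Omega(D)$, $\Pi$ for the orthogonal projector on its range, $\Omega^{-1}$ for its inverse on this range, and $\Pi^0=\sum_\alpha\Pi_\alpha^0$. The linearized vector field is
$$
L(U):=-\ic\,\Omega\,h''(U)\,\Pi .
$$

\subsection{Modes and polynomials}
Choose an orthonormal basis of eigenvectors of $\Omega(k)$, in $\Ran\Omega(k)$ if $k\neq0$ and in $\mathbb C^n$ if $k=0$. Multiplying by $e^{\ic k\cdot x}$, we get a Hilbert basis $(\mathsf e_\nu)$ of the complexification of $\mathcal H^0$. The mode $\nu$ has a wave vector $k_\nu$ and a frequency $\omega_\nu\in\{0\}\cup\pm\mathfrak F$. We choose the basis stable under conjugation, so that $\overline{\mathsf e_\nu}=\mathsf e_{\bar\nu}$ with $k_{\bar\nu}=-k_\nu$ and $\omega_{\bar\nu}=-\omega_\nu$.

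We set $z_\nu=\langle U,\mathsf e_\nu\rangle$. If $\omega_\nu=0$, then $k_\nu=0$ and $z_\nu$ is a constant of motion. Otherwise $|\omega_\nu|\sim\langle k_\nu\rangle$. For $\bn=(\nu_1,\dots,\nu_q)$ we write
$$
z_\bn=z_{\nu_1}\cdots z_{\nu_q},\qquad k_\bn=\sum_ik_{\nu_i},\qquad\omega_\bn=\sum_i\omega_{\nu_i},\qquad\langle\bn\rangle=\max_i\langle k_{\nu_i}\rangle .
$$
Equation \eqref{eq:pde} is generated by $H(U)=\int h(U)\,\dd x$ through the Poisson bracket
$$
\{F,G\}=-\ic\sum_\nu\omega_\nu\,\partial_{z_\nu}F\,\partial_{z_{\bar\nu}}G,\qquad\text{that is,}\qquad \dd F(U)X(U)=\{F,H\}(U).
$$

\begin{definition}
For $q\geq2$, $\mathscr P_q$ is the space of formal polynomials $\sum_{k_\bn=0}c_\bn z_\bn$, homogeneous of degree $q$, with symmetric coefficients satisfying $|c_\bn|\leq C\langle\bn\rangle^C$ for some $C$.
\end{definition}

The Taylor terms of $H$ belong to these spaces. In a bracket, the wave vector of the contracted mode is determined by the remaining ones. Hence $\{\mathscr P_q,\mathscr P_{q'}\}\subset\mathscr P_{q+q'-2}$, with a constant $C$ depending only on the degrees and on the constants of the two factors.

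\subsection{Formal operators}
The objects below depend on two parameters $N\geq2$ and $\lambda\geq1$. We write $N^{O(1)}$ for a quantity bounded by $N^C$, and $N^{-O(1)}$ for one bounded below by $N^{-C}$. The exponent $C$ is always independent of $N$, $\lambda$, $s$ and of the monomial under consideration.

A monomial $z_\bn$ is \emph{low} if it has degree at most $K$, possibly zero, and only involves modes with $|k_\nu|\leq N$. There are $N^{O(1)}$ low monomials, and they satisfy $|k_\bn|+|\omega_\bn|\lesssim N$. They are functions of $V=\sum_{|k_\nu|\leq N}z_\nu\mathsf e_\nu\in\mathcal V_N:=\one_{\leq N}\mathcal H^0$.

\begin{definition}
$\mathcal S^m$ is the class of scalar or matrix valued functions $b(\xi)$, defined for $|\xi|\geq N^C$, such that $|\partial^\beta b(\xi)|\leq N^{C_\beta}|\xi|^{m-|\beta|}$ for all $\beta$. We identify two such functions if they agree for $|\xi|\geq N^{C'}$.

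$\mathscr A^m$ is the space of the formal sums over low monomials
$$
B=\sum_\bn z_\bn\,e^{\ic k_\bn\cdot x}\,b_\bn(D),\qquad b_\bn\in\mathcal S^m,
$$
such that $B=\Pi B\Pi$. We multiply them by the rule
\begin{equation}\label{eq:product}
e^{\ic k\cdot x}a(D)\,e^{\ic k'\cdot x}a'(D)=e^{\ic(k+k')\cdot x}a(D+k')a'(D),
\end{equation}
and discard the monomials of degree larger than $K$. The \emph{symbol} of $B$ is $\sum_\bn z_\bn e^{\ic k_\bn\cdot x}b_\bn(\xi)$. Its \emph{principal symbol} is the same sum, with the $b_\bn$ taken modulo $\mathcal S^{m-1}$.
\end{definition}

We obtain an associative algebra with unit $\Pi$, and $\mathscr A^m\mathscr A^{m'}\subset\mathscr A^{m+m'}$. If $a\in\mathcal S^m$ and $|k'|\lesssim N$, then $a(\cdot+k')-a\in\mathcal S^{m-1}$. So principal symbols multiply pointwise.

\begin{definition}
An element $B\in\mathscr A^m$ is \emph{block diagonal} if $\Pi_\alpha B\Pi_\beta=0$ for $\alpha\neq\beta$. We denote by $\mathscr B^m$ the space of the block diagonal elements whose principal symbol has the form $\sum_\alpha b_\alpha(z,x,\xi)\Pi^0_\alpha(\xi)$, with $b_\alpha$ scalar.
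\end{definition}

\begin{lemma}\label{lem:comm}
$[\mathscr B^m,\mathscr B^{m'}]\subset\mathscr B^{m+m'-1}$.
\end{lemma}
\begin{proof}
It is enough to consider two terms $e^{\ic k\cdot x}a(D)$ and $e^{\ic k'\cdot x}a'(D)$ in the same block $\alpha$. Set $\pi=\Pi^0_\alpha$. We have $a=b\pi+\tilde a$ and $a'=b'\pi+\tilde a'$, with $b,b'$ scalar and $\tilde a,\tilde a'$ of one order less. Modulo $\mathcal S^{m+m'-2}$, the commutator has coefficient
$$
b[\pi,\tilde a']+b'[\tilde a,\pi]+\big(k'\cdot\nabla(b\pi)\big)b'\pi-\big(k\cdot\nabla(b'\pi)\big)b\pi\in\mathcal S^{m+m'-1}.
$$
The commutator lies in the block $\alpha$, so multiplying on both sides by $\pi$ does not change its principal symbol. This operation kills the first two terms. Since $\pi(\nabla\pi)\pi=0$, it leaves $(b'\,k'\cdot\nabla b-b\,k\cdot\nabla b')\pi$.
\end{proof}

Let $\mathcal X$ be the derivation in the variables $z$ defined by the Taylor expansion of the vector field $\one_{\leq N}X$ on $\mathcal V_N$. Then $\mathcal Xz_\bn$ is the sum of $-\ic\omega_\bn z_\bn$ and of monomials of higher degree. These have wave vector $k_\bn$ and coefficients $N^{O(1)}$. Therefore $\mathcal X$ is a derivation of our algebra, and it preserves $\mathscr A^m$ and $\mathscr B^m$. We set
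$$
\mathcal D_MB:=\mathcal XB-[M,B].
$$
For invertible $T$, a direct computation gives
\begin{equation}\label{eq:gauge}
\mathcal D_M(T^{-1}BT)=T^{-1}(\mathcal D_{M^T}B)T,\qquad M^T:=TMT^{-1}+(\mathcal XT)T^{-1},
\end{equation}
and $(M^T)^{T'}=M^{T'T}$. If $Z$ has no term of degree zero, then $T=e^Z$ is a finite sum, and
\begin{equation}\label{eq:lie}
M^{T}=\sum_{j\geq0}\frac{\ad_Z^jM}{j!}+\sum_{j\geq0}\frac{\ad_Z^j(\mathcal XZ)}{(j+1)!},\qquad T^{-1}BT=e^{-\ad_Z}B .
\end{equation}

\subsection{Symbolic calculus and paralinearization}
For a matrix valued function $a$ on $\mathbb T^d\times\mathbb R^d$, let
$$
\Op(a)u=\sum_ke^{\ic k\cdot x}a(x,k)\widehat u(k),\qquad|a|_m=\max_{|\beta|,|\beta'|\leq\sigma_0}\ \sup_{x,\xi}\,\langle\xi\rangle^{|\beta|-m}|\partial_\xi^\beta\partial_x^{\beta'}a| .
$$
We fix $\sigma_0=\sigma_0(d)$ so large that, for $|m|,|m'|\leq2$ and $|\varsigma|\leq4$,
\begin{equation}\label{eq:calculus}
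\begin{gathered}
\|\Op(a)\|_{H^\varsigma\to H^{\varsigma-m}}\lesssim|a|_m,\\
\|\Op(a)\Op(a')-\Op(aa')\|_{H^\varsigma\to H^{\varsigma-m-m'+1}}\lesssim|a|_m|a'|_{m'} .
\end{gathered}
\end{equation}
These classical bounds follow from \eqref{eq:product} by expanding the symbols in Fourier series in $x$. We set $\sigma=\sigma_0+d+1$. From now on, $U$ is called \emph{small} if it lies in a fixed, sufficiently small, ball of the space under consideration.

We need the following form of Bony's paralinearization \cite{Bon81}.

\begin{lemma}\label{lem:para}
Let $s\geq\sigma$, $\lambda\geq1$, and let $U\in\mathcal H^s$ be small. Then $W=U_{>\lambda/16}$ satisfies
$$
\big\|\one_{>\lambda/8}\big(X(U)-L(U)W\big)\big\|_0\lesssim_s\lambda^{-\frac32(s-\sigma)}\|U\|_s .
$$
\end{lemma}
\begin{proof}
Let $U_1=U_{\leq\lambda^{3/4}/16}$ and $U_2=U-U_1$. Then $\|W\|_\sigma\leq\|U_2\|_\sigma\lesssim_s\lambda^{-\frac34(s-\sigma)}\|U\|_s$. Taylor's formula in the algebra $H^\sigma$ gives
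$$
\nabla h(U)-h''(U)W=\nabla h(U_1)+h''(U_1)(U_2-W)+O_{H^\sigma}(\|U_2\|_\sigma^2).
$$
The spectrum of $U_2-W$ lies in $|k|\leq\lambda/16$. So, once $\one_{>\lambda/8}$ is applied, only the frequencies larger than $\lambda/16$ of $\nabla h(U_1)$ and $h''(U_1)$ contribute. By Moser's estimate, these parts have $H^\sigma$ norm
$$
\lesssim_s\lambda^{\sigma-6s}\|U_1\|_{6s}\lesssim_s\lambda^{\sigma-\frac32s}\|U\|_s .
$$
We conclude by applying $-\ic\Omega$ and using $W=\Pi W$.
\end{proof}

\section{Normal form}

\subsection{A Birkhoff normal form for the low modes}
For $\omega\in\mathfrak F$, define the super-action $J_\omega=\sum_{\omega_\nu=\omega}z_\nu z_{\bar\nu}$. The point of the next statement is that the loss $\kappa$ does not depend on $s$.

\begin{proposition}\label{prop:low}
There are $\kappa=\kappa(K)\geq\sigma$ and polynomials $I_\omega$, $\omega\in\mathfrak F$, such that for all $s\geq\kappa$ and all small $U\in\mathcal H^s$,
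$$
|I_\omega(U)-J_\omega(U)|\lesssim_s\omega^{\kappa-2s}\|U\|_s^3,\qquad|\dd I_\omega(U)X(U)|\lesssim_s\omega^{\kappa-2s}\|U\|_s^{K+1}.
$$
\end{proposition}
\begin{proof}
Let $H_2$ be the quadratic part of $H$. For a monomial $z_\bn$, let $n_\omega$ be the number of its factors with frequency $\omega$ minus the number of those with frequency $-\omega$. Then
$$
\{z_\bn,H_2\}=-\ic\omega_\bn z_\bn,\qquad\{z_\bn,J_\omega\}=-\ic n_\omega\omega z_\bn,\qquad\omega_\bn=\sum_{\omega\in\mathfrak F}n_\omega\omega .
$$
By \eqref{eq:NR} with $c=0$, a monomial of degree at most $K$ either commutes with all the $J_\omega$, or satisfies $|\omega_\bn|\gtrsim\langle\bn\rangle^{-C}$.

We work in the Lie algebra $\bigoplus_{q\geq2}\mathscr P_q$, modulo degrees larger than $K$. Dividing by $\omega_\bn$, we remove the monomials of the second kind from $H$, degree by degree. This gives $G_q\in\mathscr P_q$, $3\leq q\leq K$, such that the automorphism $\Phi=e^{\{G_K,\cdot\}}\cdots e^{\{G_3,\cdot\}}$ satisfies $\{J_\omega,\Phi H\}=0$ for all $\omega$. Let $I_\omega$ be the polynomial of degree at most $K$ which represents $\Phi^{-1}J_\omega$. Its quadratic part is $J_\omega$, and $\{I_\omega,H\}$ has no term of degree at most $K$.

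The coefficients of $I_\omega$ are bounded by $C\langle\bn\rangle^C$, uniformly in $\omega$. Moreover, each of its monomials has at least two factors with $\langle k_\nu\rangle\gtrsim\omega$. Indeed, this is true for $J_\omega$. A bracket with $G_q$ removes only one factor, and $k_\bn=0$ forces the two largest $\langle k_{\nu_i}\rangle$ to be comparable.

We now use $|z_\nu|\leq\langle k_\nu\rangle^{1-s}\|U\|_{s-1}$. The $q$-linear form associated with the part of degree $q$ of $I_\omega$ has, on $\mathcal H^{s-1}$, a norm
$$
\lesssim_s\sum_{j\in\mathbb N,\ j\gtrsim\omega}j^{C+qd+2-2s}\lesssim_s\omega^{\kappa-2s},
$$
provided that $s\geq\kappa\geq C+Kd+4$. The first estimate follows. For the second one, write $X=X_1+\cdots+X_{K-1}+X_{\geq K}$, with $X_j$ homogeneous of degree $j$. We have $\|X_j(U)\|_{s-1}\lesssim_s\|U\|_s^j$ and $\|X_{\geq K}(U)\|_{s-1}\lesssim_s\|U\|_s^K$. In $\dd I_\omega(U)X(U)$ the terms of degree at most $K$ cancel, and the multilinear bound applies to the others.
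\end{proof}

\subsection{About the resonant directions}

\begin{lemma}\label{lem:weight}
There are $\gamma=N^{-O(1)}$ and functions $p_\alpha\in\mathcal S^1$, smooth and homogeneous of degree one on $\mathbb R^d\setminus\{0\}$, such that $\frac12|\xi|\leq p_\alpha(\xi)\leq2|\xi|$ and, for every low monomial $z_\bn$,
$$
\Big|c_\alpha k_\bn\cdot\frac{\xi}{|\xi|}-\omega_\bn\Big|\leq3\gamma\quad\Longrightarrow\quad k_\bn\cdot\nabla p_\alpha(\xi)=0 .
$$
\end{lemma}
\begin{proof}
We fix $\alpha$ and write $\theta=\xi/|\xi|$.

\medskip

\noindent\underline{\emph{Step 1: The arrangement of resonances.}} To each low monomial with $k_\bn\neq0$ we associate the affine hyperplane $\Sigma_\bn=\{y\in\mathbb R^d\ |\ c_\alpha k_\bn\cdot y=\omega_\bn\}$. A \emph{flat} is a nonempty intersection of such hyperplanes. We write it $F=v_F+\mathcal K_F^\perp$, where $\mathcal K_F$ is a linear subspace and $v_F\in\mathcal K_F$. We claim that there is $\Gamma=N^{O(1)}$, $\Gamma\geq1$, such that:
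\begin{itemize}
\item[(a)] there are at most $\Gamma$ flats;
\item[(b)] $\big||v_F|-1\big|\geq1/\Gamma$ for every flat $F$;
\item[(c)] if a point $\theta$ is within $\eta<1/\Gamma$ of two flats $F$ and $F'$, then $F\cap F'\neq\emptyset$ and $\dist(\theta,F\cap F')\leq\Gamma\eta$.
\end{itemize}

A flat of codimension $j$ is the intersection of $j\leq d$ hyperplanes $\Sigma_{\bn_i}$ with independent $k_{\bn_i}$. This gives (a). Let $(k_i^*)$ be the basis of $\mathcal K_F$ dual to $(k_{\bn_i})$. By Cramer's rule, its entries are rational with numerators and denominators $N^{O(1)}$. We have $c_\alpha v_F=\sum_i\omega_{\bn_i}k_i^*$. Collecting equal frequencies, we write this vector as $\sum_\omega\omega a_\omega$, with at most $dK$ distinct $\omega\in\mathfrak F$. If all the $a_\omega$ vanish, then $v_F=0$. Otherwise \eqref{eq:NR} applies with $c=|c_\alpha|$. In both cases (b) holds.

For (c), assume first that $F'=\Sigma_\bn$. Let $y$ be the point of $F$ closest to $\theta$, so that $|c_\alpha k_\bn\cdot y-\omega_\bn|\lesssim N\eta$. If $k_\bn\notin\mathcal K_F$, its component in $\mathcal K_F^\perp$ has length $N^{-O(1)}$, because the square of this length is a ratio of Gram determinants of integer vectors. Moving $y$ along this component by $N^{O(1)}\eta$, we reach $F\cap F'$. If $k_\bn\in\mathcal K_F$, then $c_\alpha k_\bn\cdot y-\omega_\bn=c_\alpha k_\bn\cdot v_F-\omega_\bn$ is a rational combination of frequencies of the kind above. By \eqref{eq:NR} with $c=0$, it is either zero or of size $N^{-O(1)}$. For $\Gamma$ large it must vanish, and then $F\subset F'$. In the general case, we write $F'$ as an intersection of at most $d$ hyperplanes, iterate, and enlarge $\Gamma$.

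\medskip

\noindent\underline{\emph{Step 2: Retractions.}} Call a flat \emph{active} if it has codimension less than $d$ and $|v_F|<1$. By (b), the other flats are at distance at least $1/\Gamma$ from the unit sphere. For an active flat $F$, let $\xi^\perp$ be the projection of $\xi$ on $\mathcal K_F^\perp$, and set
$$
\Theta_F(\xi)=\xi^\perp+\frac{|\xi^\perp|}{\sqrt{1-|v_F|^2}}\,v_F .
$$
This map is homogeneous of degree one, it is invariant under translations by $\mathcal K_F$, and $\Theta_F(\xi)-\xi\in\mathcal K_F$. If $|\theta|=1$ and $\eta=\dist(\theta,F)=|\theta-\theta^\perp-v_F|$, then $\big||\theta^\perp|^2-(1-|v_F|^2)\big|\leq2\eta$. Since $1-|v_F|^2\geq1/\Gamma$, we get
\begin{equation}\label{eq:retraction}
|\Theta_F(\theta)-\theta|\leq3\Gamma\dist(\theta,F).
\end{equation}
Where $\dist(\theta,F)\leq1/(6\Gamma)$, we have $|\theta^\perp|^2\geq1/(2\Gamma)$ and $|\Theta_F(\theta)|\geq1/2$. There $\Theta_F$ is smooth, and each of its derivatives is $N^{O(1)}$.

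\medskip

\noindent\underline{\emph{Step 3: Induction on the codimension.}} For $j=d,d-1,\dots,1$, we construct $\delta_j=N^{-O(1)}$ and a smooth function $p^{(j)}\in\mathcal S^1$, homogeneous of degree one, such that $\big|p^{(j)}(\xi)-|\xi|\big|\leq\frac{d-j}{2d}|\xi|$ and
\begin{equation}\label{eq:induction}
\operatorname{codim}F\geq j\quad\text{and}\quad\dist(\theta,F)<\delta_j\quad\Longrightarrow\quad\nabla p^{(j)}(\xi)\perp\mathcal K_F .
\end{equation}
We start with $p^{(d)}=|\xi|$ and $\delta_d=1/\Gamma$, for which \eqref{eq:induction} is void. Given $p=p^{(j+1)}$, we set
$$
p^{(j)}=p+\sum_Fg_F,\qquad g_F=\chi\Big(\frac{\dist(\theta,F)}{\delta_j}\Big)\,(p\circ\Theta_F-p),
$$
where $F$ runs over the active flats of codimension $j$. We choose $\delta_j=N^{-O(1)}$ so small that
$$
14\,\Gamma\delta_j<\delta_{j+1}\qquad\text{and}\qquad6\,\Gamma^2\delta_j\sup|\nabla p|\leq\frac1{2d}.
$$
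By (a) and Step 2, $p^{(j)}$ belongs to $\mathcal S^1$ and $|p^{(j)}-p|\leq|\xi|/(2d)$.

Let $F'$ be a flat of codimension at least $j$, which we may assume to be active, and let $\mathcal C=\{\xi\ |\ \dist(\theta,F')<\delta_j\}$. We claim that $g_F=0$ on $\mathcal C$ for every $F\neq F'$ in the sum. Indeed, let $\theta\in\mathcal C$ be a unit vector with $\dist(\theta,F)\leq2\delta_j$. By (c), $F''=F\cap F'$ is a flat within $2\Gamma\delta_j$ of $\theta$. Its codimension is larger than $j$. By \eqref{eq:retraction}, the points of the segment $[\theta,\Theta_F(\theta)]$ have their directions within $12\Gamma\delta_j$ of $\theta$, hence at distance less than $\delta_{j+1}$ from $F''$. This segment is parallel to $\mathcal K_F\subset\mathcal K_{F''}$. By the induction hypothesis $p$ is constant on it, and the claim follows.

Thus, on the open cone $\mathcal C$, we have $p^{(j)}=p$ if $\operatorname{codim}F'>j$, and $p^{(j)}=p\circ\Theta_{F'}$ if $\operatorname{codim}F'=j$. In both cases \eqref{eq:induction} holds. We conclude by taking $p_\alpha=p^{(1)}$, and for $\gamma$ the minimum over $\alpha$ of $|c_\alpha|\delta_1/4$.
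\end{proof}

We can now define the multiplier which selects the frequencies above $\lambda$:
\begin{equation}\label{eq:P0}
P^0_\lambda:=\sum_\alpha\sgn(c_\alpha)\,(1-\chi)\big(p_\alpha(D)/\lambda\big)\,\Pi_\alpha(D)\in\mathscr B^0 .
\end{equation}
The cut-offs in \eqref{eq:P0} vanish for $|\xi|\leq\lambda/2$ and equal $1$ for $|\xi|\geq4\lambda$.

\subsection{A normal form for the linearized equation}
Let $\ell(u,\xi)=A(\xi)h''(u)\Pi^0(\xi)$. This matrix vanishes on $\ker A(\xi)$. On $\Ran A(\xi)$ it is the restriction of $A(\xi)h''(u)$, which is diagonalizable because $h''(u)>0$. Let $\pi_\alpha(u,\xi)$ be the spectral projector of $\ell$ for the spectrum close to $c_\alpha|\xi|$. It is smooth, homogeneous of degree zero in $\xi$, and $\pi_\alpha(0,\xi)=\Pi_\alpha^0(\xi)$. By (H2),
\begin{equation}\label{eq:pi}
\pi_\alpha=\Pi^0\pi_\alpha\Pi^0,\qquad\ell\pi_\alpha=\pi_\alpha\ell=\ell_\alpha\pi_\alpha\quad\text{with }\ell_\alpha(u,\xi)\text{ scalar}.
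\end{equation}
In formal computations, we evaluate these functions at $u=V(x)$ and replace them by their Taylor polynomials of degree $K$ in $z$. In the same way, $\mathbf L\in\mathscr A^1$ denotes the Taylor polynomial of $L(V)$. Its term of degree zero is $-\ic\Omega$, and its principal symbol is $-\ic\ell$.

\begin{proposition}\label{prop:formal}
There is an invertible formal operator $T$, independent of $\lambda$ and with term of degree zero $\Pi$, such that $\mathbf P=T^{-1}P_\lambda^0T$ belongs to $\mathscr A^0$ and satisfies $\mathcal D_{\mathbf L}\mathbf P=0$. The symbol of $\mathbf P$ has the form
\begin{equation}\label{eq:symbolP}
\sum_\alpha b_\alpha(z,x,\xi)\,\pi_\alpha(V(x),\xi)+\tilde b(z,x,\xi),
\end{equation}
with $b_\alpha$ scalar of order $0$ and $\tilde b$ of order $-1$.
\end{proposition}
\begin{proof}
Let $M\in\mathscr A^1$ have $-\ic\Omega$ as its term of degree zero, and let $Z$ be homogeneous of degree $q\geq1$. By \eqref{eq:lie}, passing from $M$ to $M^{e^Z}$ does not change the terms of degree less than $q$. In degree $q$, a term $z_\bn e^{\ic k_\bn\cdot x}b(D)$ of $\Pi_\alpha Z\Pi_\beta$ contributes the same term with $b$ multiplied by $\ic\Delta_{\alpha\beta}^\bn$, where
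$$
\Delta_{\alpha\beta}^\bn(\xi)=\Lambda_\alpha(\xi+k_\bn)-\Lambda_\beta(\xi)-\omega_\bn .
$$

\noindent\underline{\emph{Step 1: Decoupling of the speeds.}} If $\alpha\neq\beta$, then $c_\alpha\neq c_\beta$, so $1/\Delta^\bn_{\alpha\beta}\in\mathcal S^{-1}$. We can therefore remove the off-diagonal terms of degree $1,\dots,K$ in turn, with generators $Z\in\mathscr A^0$. We get $T_1\in\mathscr A^0$, with inverse in $\mathscr A^0$, such that $M_1=\mathbf L^{T_1}\in\mathscr A^1$ is block diagonal.

\medskip

\noindent\underline{\emph{Step 2: The blocks are scalar at leading order.}} In this step we compute with principal symbols. Let $\mathsf t$ be that of $T_1$. By \eqref{eq:gauge}, that of $M_1$ is $\mathsf m=-\ic\,\mathsf t\ell\mathsf t^{-1}$. Both $\mathsf t\pi_\alpha\mathsf t^{-1}$ and $\Pi_\alpha^0$ are idempotents which commute with $\mathsf m$, and they agree in degree zero.

Suppose that they differ, and let $Y=\Pi^0Y\Pi^0$ be the nonzero part of lowest degree of their difference. The commutation with $\mathsf m$ gives $[A,Y]=0$, so $Y$ is block diagonal. The idempotence gives $Y=\Pi^0_\alpha Y+Y\Pi^0_\alpha$, so the diagonal blocks of $Y$ vanish. This is a contradiction, and therefore
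\begin{equation}\label{eq:conjpi}
\mathsf t\pi_\alpha\mathsf t^{-1}=\Pi^0_\alpha .
\end{equation}
With \eqref{eq:pi}, we obtain $\mathsf m\Pi_\alpha^0=-\ic\ell_\alpha\Pi_\alpha^0$. This means that $M_1\in\mathscr B^1$.

\medskip

\noindent\underline{\emph{Step 3: Averaging inside the blocks.}} Let $\psi^\bn_\alpha(\xi)=c_\alpha k_\bn\cdot\xi/|\xi|-\omega_\bn$. By (H1), $\Delta_{\alpha\alpha}^\bn-\psi_\alpha^\bn\in\mathcal S^{-1}$. With $\gamma$ given by Lemma \ref{lem:weight}, it follows that
$$
\frac{1-\chi(\psi_\alpha^\bn/\gamma)}{\Delta_{\alpha\alpha}^\bn}\in\mathcal S^0 .
$$
Given $M\in\mathscr B^1$, we define $Z\in\mathscr B^1$ by multiplying the coefficients of the terms of degree $q$ of $M$ by $\ic$ times these scalar symbols. By \eqref{eq:lie} and Lemma \ref{lem:comm}, $M^{e^Z}$ still belongs to $\mathscr B^1$. Its coefficients of degree $q$ are those of $M$ multiplied by $\chi(\psi_\alpha^\bn/\gamma)$.

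We do this for $q=1,\dots,K$, starting from $M_1$, and call $T_2$ the product of the exponentials. In $M_2=M_1^{T_2}$, the coefficient of $z_\bn$ in the block $\alpha$ is supported in $\{|\psi_\alpha^\bn|\leq2\gamma\}$.

\medskip

\noindent\underline{\emph{Step 4: Conclusion.}} Let $\xi$ be in this support, with $|\xi|\geq N^C$ and $C$ large. Then $|\psi_\alpha^\bn|\leq3\gamma$ on the segment $[\xi,\xi+k_\bn]$, and Lemma \ref{lem:weight} gives $p_\alpha(\xi+k_\bn)=p_\alpha(\xi)$. Hence $[M_2,P_\lambda^0]=0$. Since $\mathcal XP_\lambda^0=0$, we have $\mathcal D_{M_2}P_\lambda^0=0$. With $T=T_2T_1$, \eqref{eq:gauge} gives $\mathcal D_{\mathbf L}\mathbf P=0$.

The operator $T_2$ may have positive order. Nevertheless, \eqref{eq:lie} and Lemma \ref{lem:comm} show that $T_2^{-1}P_\lambda^0T_2\in\mathscr B^0$. Let $\sum_\alpha b_\alpha\Pi_\alpha^0$ be its principal symbol. Then $\mathbf P\in\mathscr A^0$, and \eqref{eq:conjpi} gives \eqref{eq:symbolP}.
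\end{proof}

We now turn $\mathbf P$ into a true operator. In what follows, $\|\cdot\|_{\mathscr L}$ is the operator norm on $H^{-1/2}(\mathbb T^d;\mathbb C^n)$.

\begin{proposition}\label{prop:high}
There is $C_K\geq1$ with the following property. For all $N\geq2$ and $\lambda\geq N^{C_K}$, there is a smooth map $U\mapsto P_\lambda(U)\in\mathscr L(H^{-1/2})$, defined for small $U\in\mathcal H^\sigma$, such that
\begin{gather}
P_\lambda(U)=\Pi\one_{>\lambda/8}P_\lambda(U)\one_{>\lambda/8}\Pi,\label{eq:loc}\\
\|P_\lambda(U)-P_\lambda^0\|_{\mathscr L}\leq N^{C_K}\|U\|_\sigma,\label{eq:close}
\end{gather}
and, for all $s\geq\sigma$ and all small $U\in\mathcal H^s$,
\begin{equation}\label{eq:defect}
\big\|\dd P_\lambda(U)X(U)-[L(U),P_\lambda(U)]\big\|_{\mathscr L}\lesssim_sN^{C_K}\big(\|U\|_s^{K+1}+N^{-s}\|U\|_s\big).
\end{equation}
\end{proposition}
\begin{proof}
\noindent\underline{\emph{Step 1: Definition.}} The proof of Proposition \ref{prop:formal} involves a bounded number of operations. So all the symbols are defined, and all the identities hold, for $|\xi|\geq N^C$, with one exponent $C$. Each term of $\mathbf P$ contains the factor $P_\lambda^0$, shifted by at most $KN$. If $\lambda\geq N^{C_K}$ and $C_K$ is large, the coefficients of $\mathbf P$ thus vanish for $|\xi|\leq\lambda/3$. We extend them by zero. Then $\mathcal D_{\mathbf L}\mathbf P=0$ becomes, monomial by monomial, an identity between operators on $\mathbb T^d$.

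Let $\zeta(\xi)$ be smooth, equal to $0$ for $|\xi|\leq1/4$ and to $1$ for $|\xi|\geq1/3$. Let $z$ be the coordinates of $V=U_{\leq N}$. We set
\begin{gather*}
\mathsf b(U)=\zeta(\xi/\lambda)\sum_\alpha b_\alpha(z,x,\xi)\,\pi_\alpha(U(x),\xi),\\
P_\lambda(U)=\zeta(2D/\lambda)\,\Pi\,\Op\big(\mathsf b(U)+\zeta(\xi/\lambda)\tilde b\big)\,\Pi .
\end{gather*}
Here $\pi_\alpha$ is the exact projector, evaluated at the full function $U$. Property \eqref{eq:loc} is clear. By \eqref{eq:symbolP}, the Taylor polynomial of degree $K$ of the restriction of $P_\lambda$ to $\mathcal V_N$ is $\mathbf P$. In particular $P_\lambda(0)=P_\lambda^0$.

\medskip

\noindent\underline{\emph{Step 2: The defect is of order zero.}} Call a map \emph{regular} if it is smooth on a small ball, independent of $N$ and $\lambda$, and if its derivatives of order $0$ to $K+1$ are $N^{O(1)}$ there. Since $H^{\sigma-1}\subset C^{\sigma_0}$, the symbols $\mathsf b(U)$, $\zeta(\xi/\lambda)\tilde b$ and $h''(U)$ are regular functions of $U\in\mathcal H^{\sigma-1}$, for the norms $|\cdot|_0$, $|\cdot|_{-1}$ and $|\cdot|_0$ respectively. By \eqref{eq:calculus}, $P_\lambda$ is regular from $\mathcal H^{\sigma-1}$ to $\mathscr L(H^{-1/2})$. This gives \eqref{eq:close}.

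We cut off $\ell$ near $\xi=0$. By (H1), \eqref{eq:calculus} and \eqref{eq:pi},
$$
L(U)=-\ic\Op\big(\ell(U(x),\xi)\big)+L_0(U),\qquad P_\lambda(U)=\Op(\mathsf b(U))+P_{-1}(U).
$$
Here $L_0$ is regular with values in $\mathscr L(H^{-1/2})$, and $P_{-1}$ is regular with values in the bounded operators $H^\varsigma\to H^{\varsigma+1}$, for $\varsigma=-\frac32$ and $\varsigma=-\frac12$. By \eqref{eq:pi}, the matrices $\ell(U(x),\xi)$ and $\mathsf b(U)$ commute \emph{exactly}. So $[\Op(\ell),\Op(\mathsf b)]$ is a difference of two remainders as in \eqref{eq:calculus}, which are bounded bilinear functions of the symbols. Moreover $X$ is regular from $\mathcal H^\sigma$ to $\mathcal H^{\sigma-1}$. We conclude that
$$
\mathcal R(U):=\dd P_\lambda(U)X(U)-[L(U),P_\lambda(U)]
$$
is regular from $\mathcal H^\sigma$ to $\mathscr L(H^{-1/2})$. The same holds for the map $\mathcal R_N$ obtained by replacing $X$ with $\one_{\leq N}X$.

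\medskip

\noindent\underline{\emph{Step 3: The defect is small.}} On $\mathcal V_N$, the Taylor polynomial of degree $K$ of $\mathcal R_N$ is $\mathcal D_{\mathbf L}\mathbf P=0$. For $V=U_{\leq N}$ we thus have
\begin{align*}
\|\mathcal R_N(V)\|_{\mathscr L}&\leq N^{O(1)}\|V\|_\sigma^{K+1},\\
\|\mathcal R(V)-\mathcal R_N(V)\|_{\mathscr L}&\leq N^{O(1)}\|X(V)_{>N}\|_{\sigma-1}\lesssim_sN^{O(1)}N^{\sigma-s}\|U\|_s,\\
\|\mathcal R(U)-\mathcal R(V)\|_{\mathscr L}&\leq N^{O(1)}\|U_{>N}\|_\sigma\leq N^{O(1)}N^{\sigma-s}\|U\|_s .
\end{align*}
The exponents $O(1)$ do not depend on $s$. Adding these bounds and enlarging $C_K$, we obtain \eqref{eq:defect}.
\end{proof}

\section{Dynamical consequences: proof of Theorem \ref{thm:main}}

\noindent\underline{\emph{Step 1: Parameters.}} Given $r\geq1$, let $K=\lceil r\rceil+2$. Let $\kappa$ and $C_K$ be given by Propositions \ref{prop:low} and \ref{prop:high}. We set
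$$
\delta=\frac1{2(\kappa+d)},\qquad\lambda_0=\varepsilon^{-\delta},\qquad N=\lambda_0^{1/C_K},\qquad s_r=\max\Big(\kappa,\ 6\sigma+2,\ \frac{4KC_K}\delta\Big).
$$
For $s\geq s_r$ and $\varepsilon$ small, we have $N\geq2$ and
\begin{equation}\label{eq:parameters}
N^{C_K}=\lambda_0\leq\lambda_0^{\kappa+d}=\varepsilon^{-1/2},\qquad N^{-s}\leq\varepsilon^K,\qquad\lambda_0^{-s/4}\leq\varepsilon^K .
\end{equation}

\medskip

\noindent\underline{\emph{Step 2: Setting of the bootstrap.}} Equation \eqref{eq:pde} is a first order hyperbolic system, symmetrized by $h''(U)$, with the source term of order zero $-\ic(\Omega-A)(D)\nabla h(U)$. By the classical local theory \cite{Kat75}, for $s>d/2+1$ it has a unique local solution in $C^0H^s\cap C^1H^{s-1}$. This solution can be continued as long as it stays in a small ball of $H^s$, and it takes its values in $\mathcal H^s$.

We treat positive times, the other case being identical. Assume that
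$$
\|U(t)\|_s\leq C_*\varepsilon\quad\text{on }[0,t_*],\qquad t_*\leq\varepsilon^{-r}.
$$
We shall prove that on this interval
\begin{equation}\label{eq:goal}
\|U(t)\|_s^2\leq C_s\varepsilon^2+O(\varepsilon^{5/2}).
\end{equation}
Here and below, $C_s\geq1$ depends only on $s$ and on the system, while $O(\cdot)$ may also depend on $r$ and $C_*$. Taking $C_*^2=4C_s$ and $\varepsilon$ small, the theorem then follows by continuity.

\medskip

\noindent\underline{\emph{Step 3: Low modes.}} Since $K+1-r\geq3$, Proposition \ref{prop:low} gives
$$
\omega^{2s}|J_\omega(U(t))-J_\omega(U(0))|=O(\omega^\kappa\varepsilon^3).
$$
The modes with $|k_\nu|\leq4\lambda_0$ have $O(\lambda_0^d)$ distinct frequencies, all of size $O(\lambda_0)$. We sum over these frequencies, and recall that the modes with $\omega_\nu=0$ are constant. By \eqref{eq:parameters},
\begin{equation}\label{eq:lowfinal}
\|U(t)_{\leq4\lambda_0}\|_s^2\leq C_s\varepsilon^2+O(\lambda_0^{\kappa+d}\varepsilon^3)=C_s\varepsilon^2+O(\varepsilon^{5/2}).
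\end{equation}

\medskip

\noindent\underline{\emph{Step 4: The action above $\lambda$.}} For $\lambda\in\{\lambda_0,2\lambda_0,4\lambda_0,\dots\}$, we set
$$
W_\lambda=U_{>\lambda/16},\qquad\mathcal Q_\lambda=\operatorname{Re}\big\langle\Omega^{-1}P_\lambda(U)W_\lambda,W_\lambda\big\rangle .
$$
Write $\partial_tW_\lambda=L(U)W_\lambda+g_\lambda$. The operator $\Omega^{-1}L(U)=-\ic\Pi h''(U)\Pi$ is skew-adjoint. Therefore
$$
\langle\Omega^{-1}P_\lambda W_\lambda,LW_\lambda\rangle=-\langle\Omega^{-1}LP_\lambda W_\lambda,W_\lambda\rangle,
$$
and we obtain
\begin{align*}
\frac{\dd\mathcal Q_\lambda}{\dd t}={}&\operatorname{Re}\big\langle\Omega^{-1}\big(\dd P_\lambda(U)X(U)-[L,P_\lambda]\big)W_\lambda,W_\lambda\big\rangle\\
&+\operatorname{Re}\langle\Omega^{-1}P_\lambda g_\lambda,W_\lambda\rangle+\operatorname{Re}\langle\Omega^{-1}P_\lambda W_\lambda,g_\lambda\rangle .
\end{align*}
The operator $\Omega^{-1}$ maps $H^{-1/2}$ to $H^{1/2}$. By \eqref{eq:close} and \eqref{eq:parameters}, $\|P_\lambda-P_\lambda^0\|_{\mathscr L}=O(\varepsilon^{1/2})$, so $P_\lambda$ is uniformly bounded. By \eqref{eq:loc}, only $\one_{>\lambda/8}g_\lambda$ contributes, and Lemma \ref{lem:para} estimates this function. Together with \eqref{eq:defect} and \eqref{eq:parameters}, this yields
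$$
\Big|\frac{\dd\mathcal Q_\lambda}{\dd t}\Big|=O\Big(\varepsilon^K\|W_\lambda\|_{-1/2}^2+\varepsilon\lambda^{-\frac32(s-\sigma)}\|W_\lambda\|_{-1/2}\Big).
$$
Since $\|W_\lambda\|_{-1/2}=O(\varepsilon\lambda^{-s-1/2})$ and $s\geq6\sigma+2$, we get
\begin{equation}\label{eq:dQ}
\lambda^{2s+1}\Big|\frac{\dd\mathcal Q_\lambda}{\dd t}\Big|=O\big(\varepsilon^K\lambda^{2s+1}\|W_\lambda\|_{-1/2}^2+\varepsilon^2\lambda^{-s/4}\big).
\end{equation}

\medskip

\noindent\underline{\emph{Step 5: Summation and conclusion.}} Let $\mathcal E=\sum_\lambda\lambda^{2s+1}\mathcal Q_\lambda$. Summing geometric series, we find
\begin{equation}\label{eq:dyadic}
\sum_\lambda\lambda^{2s+1}\|W_\lambda\|_{-1/2}^2\leq C_s\|U\|_s^2,\qquad\|U_{>4\lambda_0}\|_s^2\leq C_s\sum_\lambda\lambda^{2s+1}\|U_{>4\lambda}\|_{-1/2}^2 .
\end{equation}
We integrate \eqref{eq:dQ} in time and sum over $\lambda$. By \eqref{eq:parameters} and \eqref{eq:dyadic},
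$$
|\mathcal E(t)-\mathcal E(0)|=O(\varepsilon^{K+2-r})=O(\varepsilon^4).
$$
On the other hand, $\Omega^{-1}P_\lambda^0=\sum_\alpha|\Lambda_\alpha|^{-1}(1-\chi)(p_\alpha/\lambda)\Pi_\alpha$ and $|\Lambda_\alpha(\xi)|\sim|\xi|$. Hence
$$
\|U_{>4\lambda}\|_{-1/2}^2\lesssim\langle\Omega^{-1}P_\lambda^0W_\lambda,W_\lambda\rangle\lesssim\|W_\lambda\|_{-1/2}^2,
$$
with constants depending only on the system. Using $\|P_\lambda-P_\lambda^0\|_{\mathscr L}=O(\varepsilon^{1/2})$ and \eqref{eq:dyadic}, we deduce that
$$
\|U(t)_{>4\lambda_0}\|_s^2\leq C_s\mathcal E(t)+O(\varepsilon^{5/2}),\qquad\mathcal E(0)\leq C_s\varepsilon^2+O(\varepsilon^{5/2}).
$$
Together with \eqref{eq:lowfinal}, these bounds give \eqref{eq:goal}. Theorem \ref{thm:main} is proved.\qed

\appendix

\section{Small divisor estimates}

In this appendix we prove the following result.

\begin{proposition}\label{prop:NR}
Under the assumptions of Theorem \ref{thm:EM}, or of Theorem \ref{thm:EP}, condition {\rm (H3)} holds for all $R$ outside a set of Hausdorff dimension zero.
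\end{proposition}

Time plays no role here, and we write $t=R^2$. For real $y>0$ and $1\leq j\leq m$, let $\mu_{j,y}(t)$ be the $j$-th eigenvalue of
$$
S_y(t)=y\operatorname{diag}(c_1^2,\dots,c_m^2)+t\,ww^{\mathsf T}.
$$
We call $(j,y)$ a \emph{longitudinal label}. In the Euler--Maxwell case, where $m\geq2$, we also have the \emph{transverse labels} $(0,y)$, $y\geq0$, with $\mu_{0,y}(t)=y+t|w|^2$. By \eqref{eq:squares}, each element of $\mathfrak F$ equals $\sqrt{\mu_{j,y}(R^2)}$ for some label with $y$ an integer.

\begin{lemma}\label{lem:indep}
Let $\mu_1,\dots,\mu_q$ be the functions attached to $q$ distinct labels, and let $a_1,\dots,a_q\in\mathbb R^d$ be not all zero. Then $t\mapsto\big|\sum_i\sqrt{\mu_i(t)}\,a_i\big|$ is not constant on any nonempty open interval of $(0,\infty)$.
\end{lemma}
\begin{proof}
\noindent\underline{\emph{Step 1: The longitudinal branches.}} Let $y>0$ and $t\in\mathbb R$. An eigenvector of $S_y(t)$ orthogonal to $w$ would be an eigenvector of $\operatorname{diag}(c_j^2)$, hence a multiple of a coordinate vector. This is impossible, since no $w_j$ vanishes. So the eigenvalues of $S_y(t)$ are simple. They are holomorphic near every real $t$, and their derivative $(w\cdot e)^2$, where $e$ is a unit eigenvector, is positive.

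The determinant of $S_y(t)$ vanishes only at $t_y=-y/\sum_j(w_j/c_j)^2$. At this point exactly one eigenvalue vanishes, and its zero is simple. Finally, the characteristic polynomial
$$
\prod_j(\mu-yc_j^2)-t\sum_jw_j^2\prod_{l\neq j}(\mu-yc_l^2)
$$
has degree one in $t$, with coprime coefficients in $\mathbb C[\mu]$. It is therefore irreducible, and analytic continuation in $t$ permutes its roots transitively.

\medskip

\noindent\underline{\emph{Step 2: Products are not squares.}} Let $\mathbb K=\mathbb C(t,\mu_1,\dots,\mu_q)$. We claim that $\mu_i\mu_l$ is not a square in $\mathbb K$ if $i\neq l$. By Step 1, every analytic continuation of an element of $\mathbb K$ is meromorphic near each real point. So it suffices to find a continuation of $\mu_i\mu_l$ with a simple real zero. Let $(j,y)$ and $(j',y')$ be the two labels.
\begin{itemize}
\item If both are transverse, then $y\neq y'$, and $-y/|w|^2$ is a simple zero.
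\item If both are longitudinal, continue $\mu_i$ to the branch which vanishes at $t_y$. The continuation of $\mu_l$ along the same path does not vanish there. Indeed, either $y'\neq y$, or it is another eigenvalue of the same matrix.
\item If the first is transverse and the second longitudinal, continue $\mu_l$ to a branch which does not vanish at $-y/|w|^2$. Such a branch exists because $m\geq2$.
\end{itemize}

\noindent\underline{\emph{Step 3: Conclusion.}} Suppose that
$$
\sum_i|a_i|^2\mu_i+2\sum_{i<l}(a_i\cdot a_l)\sqrt{\mu_i}\sqrt{\mu_l}
$$
is constant on an interval. This is an identity in $\mathbb K(\sqrt{\mu_1},\dots,\sqrt{\mu_q})$, and we take its trace over $\mathbb K$. By Step 2, the cross terms have trace zero. Hence $\sum_i|a_i|^2\mu_i$ is constant. This is impossible, since each $\mu_i$ is strictly increasing.
\end{proof}

It remains to make this lemma quantitative. The use of real analytic geometry for this purpose goes back to Delort--Szeftel \cite{DS04}. We need three facts from \cite[Chapter 2]{BCR98}:
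\begin{itemize}
\item a set defined by a first order formula from semi-algebraic data is semi-algebraic;
\item a semi-algebraic function on a half-line grows at most polynomially at infinity;
\item in a semi-algebraic family of subsets of $\mathbb R$, the number of connected components is bounded.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{prop:NR}]
Fix $q$, a value of $c$ in \eqref{eq:NR}, indices $j_1,\dots,j_q$, and a compact interval $I\subset(0,\infty)$. Countably many such choices suffice. Let
$$
G(y,a,t)=\Big|\sum_{i=1}^q\sqrt{\mu_{j_i,y_i}(t)}\,a_i\Big|-c .
$$
This function is continuous and semi-algebraic. For large $Y$, let $\mathcal C_Y$ be the compact set of the $(y,a)$ such that
\begin{itemize}
\item $0\leq y_i\leq Y$, and $y_i\geq1$ if $j_i\neq0$;
\item $|y_i-y_l|\geq1$ whenever $i\neq l$ and $j_i=j_l$;
\item $1/Y\leq\max_i|a_i|\leq Y$.
\end{itemize}
We define
$$
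f(Y)=\min_{(y,a)\in\mathcal C_Y}\ \min_{[t_0,t_0+1/Y]\subset I}\ \max_{t\in[t_0,t_0+1/Y]}|G(y,a,t)| .
$$
By Lemma \ref{lem:indep} and compactness, $f(Y)>0$. Since $1/f$ is semi-algebraic, $f(Y)\geq Y^{-C}$ for large $Y$. So, for $(y,a)\in\mathcal C_Y$, the set $\{t\in I\ |\ |G(y,a,t)|<Y^{-C}\}$ contains no closed interval of length $1/Y$. It has a bounded number of components, and is thus covered by $O(1)$ intervals of length $1/Y$.

Let $N$ be a large integer and $Y=N^b$, with $b\geq3$. Distinct frequencies not larger than $N$ come from distinct labels with integers $y_i\lesssim N^2$. Hence the pairs $(y,a)$ which occur in (H3) belong to $\mathcal C_Y$. There are at most $N^{C'}$ of them, with $C'$ independent of $b$. Let $E_{N,b}$ be the set of $t\in I$ such that $|G(y,a,t)|<N^{-bC}$ for one of these pairs. It is covered by $O(N^{C'})$ intervals of length $N^{-b}$. Therefore $\limsup_NE_{N,b}$ has Hausdorff dimension at most $(C'+1)/b$, and the intersection of these sets over $b$ has dimension zero.

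For $t$ outside this intersection, there is $b$ such that \eqref{eq:NR} holds with exponent $bC$ for all large $N$. The families of pairs increase with $N$, so \eqref{eq:NR} holds for all $N\geq2$ with a larger exponent. Since $R\mapsto R^2$ is locally bi-Lipschitz, the proposition follows.
\end{proof}

\end{document}
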